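\documentclass[oneside,british]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\Sp}{\mathbb{S}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title{Dimension of harmonic measures associated to complex projective structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{37C45, 37F75, 30F40, 60B15.}
\keywords{complex projective structure, Riccati foliation, harmonic measure, dimension of measures, Poisson boundary}

\begin{abstract}
Consider a parabolic complex projective structure on a hyperbolic Riemann surface $X$ of finite type. Let $\chi$ be its Lyapunov exponent and let $\nu$ be its harmonic measure on the Riemann sphere. Deroin and Dujardin proved that $\dim\nu\le1/(2\chi)$. We show that equality holds exactly when the holonomy is injective, whether or not it is discrete. More generally, we compute $\dim\nu$ for every non-elementary flat $\mathbb{CP}^{1}$-bundle over $X$ with parabolic monodromy at the punctures.

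These statements are deduced from a dimension formula for infinitely supported random walks on $\mathrm{PSL}(2,\mathbb{C})$. Its proof shows that a loss of entropy produces a M\"obius map close to the identity which nearly preserves part of $\nu$, at a scale where $\nu$ behaves typically. The conjugates of this map force small-scale limits of $\nu$ to be periodic, and we rule this out.
\end{abstract}

\maketitle

\section{Introduction and the main result}

\subsection{Background}

Let $X=\HH^{2}/\Gamma$ be a hyperbolic Riemann surface of finite type, set $G:=\mathrm{PSL}(2,\mathbb{C})$, and let $\rho:\Gamma\to G$ be a representation. It defines a flat $\mathbb{CP}^{1}$-bundle over $X$, whose horizontal leaves form a Riccati foliation. A subgroup of $G$ is called non-elementary if it preserves no probability measure on $\mathbb{CP}^{1}$. We call $\rho$ admissible if $\rho(\Gamma)$ is non-elementary and loops around the punctures are sent to parabolic elements.

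For admissible $\rho$ there is a unique measurable $\rho$-equivariant map $\Phi:\partial\HH^{2}\to\mathbb{CP}^{1}$, defined almost everywhere (see \cite{Fu} and \cite[Section 1]{DD2}). Let $\omega_{w}$ be the harmonic measure on $\partial\HH^{2}$ seen from $w\in\HH^{2}$. The pushforwards $\nu_{w}:=\Phi\omega_{w}$ are called the harmonic measures of $\rho$. They are mutually equivalent, so we fix $w_{0}\in\HH^{2}$ and write $\nu:=\nu_{w_{0}}$. The measure $\nu$ is exact dimensional, meaning that $\log\nu(B(x,r))/\log r$ tends to a constant $\dim\nu$ as $r\to0$, for $\nu$-a.e.\ $x$.

Two quantities are expected to determine $\dim\nu$. Let $(W_{t})$ be the Brownian motion on $\HH^{2}$ generated by the Laplacian and started at $w_{0}$, and let $\gamma_{t}w_{0}$ be a point of $\Gamma w_{0}$ closest to $W_{t}$. The first quantity is the Lyapunov exponent of \cite{DD1}, which is the almost sure limit
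\[
\chi:=\lim_{t\to\infty}\frac{1}{t}\log\Vert\rho(\gamma_{t})\Vert .
\]
The second is the entropy of Brownian motion on the cover $X_{\rho}:=\HH^{2}/\ker\rho$, introduced by Kaimanovich \cite{Ka1}. The Poisson boundary $B_{\rho}$ of $X_{\rho}$ is the space of ergodic components of $\ker\rho$ in $\partial\HH^{2}$. Writing $\pi:\partial\HH^{2}\to B_{\rho}$ for the quotient map, the entropy is the almost sure limit
\[
h_{\rho}:=\lim_{t\to\infty}\frac{1}{t}\log\frac{d\pi\omega_{W_{t}}}{d\pi\omega_{w_{0}}}\left(\pi W_{\infty}\right).
\]
We have $h_{\rho}\le1$, with equality if and only if $\rho$ is injective (see Proposition \ref{prop:disc}). Set $\kappa:=1$ if $\rho(\Gamma)$ preserves a circle, and $\kappa:=2$ otherwise. The natural upper bound for $\dim\nu$ is $\min\{\kappa,h_{\rho}/(2\chi)\}$, and the problem is to decide whether
\begin{equation}
\dim\nu=\min\left\{ \kappa,\frac{h_{\rho}}{2\chi}\right\} .\label{eq:formula}
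\end{equation}

The main examples are holonomies of projective structures. A projective structure $\sigma$ on $X$ is given by a locally injective meromorphic function on $\HH^{2}$ which is equivariant under a representation $\rho_{\sigma}$. We always assume $\sigma$ to be parabolic at the punctures in the sense of \cite{DD2}, and then $\rho_{\sigma}$ is admissible. Deroin and Dujardin \cite{DD2} proved that
\begin{equation}
\chi=\frac{1}{2}+\frac{\deg\sigma}{|\mathrm{eu}(X)|}\quad\text{and}\quad\dim\nu\le\frac{1}{2\chi},\label{eq:DD}
\end{equation}
where $\deg\sigma\ge0$ is the asymptotic degree of the developing map and $\mathrm{eu}(X)$ is the Euler characteristic. They also showed that the inequality is strict when $\rho_{\sigma}$ is not injective. In their dictionary between projective structures and polynomials, equality in (\ref{eq:DD}) corresponds to Manning's formula \cite{Ma} for the dimension of the harmonic measure of a Julia set.

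When $\rho(\Gamma)$ is discrete, (\ref{eq:formula}) follows from the work of Ledrappier \cite{Le}. Deroin, Dupont and Kleptsyn \cite{DDK} recently proved the analogous formula for harmonic currents of foliations on algebraic surfaces, again assuming discrete holonomy. This assumption is restrictive. For instance, every non-elementary representation of a closed surface group which lifts to $\mathrm{SL}(2,\mathbb{C})$ is the holonomy of a projective structure on some Riemann surface \cite{GKM}.

For non-discrete groups, distinct elements may be extremely close to each other, as happens for self-similar measures with overlaps. Following Hochman \cite{Ho1}, the dimension of stationary measures was computed by Hochman and Solomyak \cite{HS} for $\mathrm{SL}(2,\mathbb{R})$, and by Rapaport and Ren \cite{RR} for $\mathrm{SL}(2,\mathbb{C})$. Both works require a finitely supported walk and exponential separation. For finite self-similar systems on $\mathbb{R}$, separation was recently removed by OpenAI \cite{OAI} and by Kittle and Kogler \cite{KK}, through an entropy inequality for sums of independent random variables. See \cite{LPZ} for finite affine systems. These results do not cover (\ref{eq:formula}): no separation is available for a general $\rho$, and the random walks which model Brownian motion have infinite support.

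\subsection{The main result}

We establish (\ref{eq:formula}) in all cases.

\begin{thm}
\label{thm:main}Let $X$ be a hyperbolic Riemann surface of finite type, let $\rho:\pi_{1}(X)\to G$ be admissible, and let $\nu$ be its harmonic measure. Then $\dim\nu=\min\{\kappa,h_{\rho}/(2\chi)\}$.
\end{thm}

We deduce Theorem \ref{thm:main} from a statement about random walks. Fix $o\in\HH^{3}$ and write $|g|:=d(o,go)$ for $g\in G$. Given a countably supported probability measure $\theta$ on $G$, let $\theta^{n}$ be its $n$th convolution power and set
\[
\lambda:=\lim_{n\to\infty}\frac{1}{n}\int|g|\,d\theta^{n}(g)\quad\text{and}\quad h:=\lim_{n\to\infty}\frac{1}{n}H(\theta^{n}),
\]
where $H$ denotes Shannon entropy.

\begin{thm}
\label{thm:walk}Let $\theta$ be a countably supported probability measure on $G$ with $H(\theta)<\infty$ and $\int|g|\,d\theta<\infty$. Suppose that $\supp\theta$ generates a non-elementary group. Set $\kappa:=1$ if this group preserves a circle, and $\kappa:=2$ otherwise. Then the $\theta$-stationary measure on $\mathbb{CP}^{1}$ has dimension $\min\{\kappa,h/\lambda\}$.
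\end{thm}

We comment briefly on the assumptions. The condition at the punctures serves only to give a finite first moment. Non-elementarity plays a much larger part, since the proof needs the repelling points of random products to be spread out. In particular, it gives no information on self-similar measures. We also use that a M\"obius map has at most two fixed points, so the argument does not treat the more general foliations of \cite{DDK}.

\subsection{Projective structures}

Write $\nu_{\sigma}$ and $\chi(\sigma)$ for the harmonic measure and the Lyapunov exponent of $\rho_{\sigma}$.

\begin{cor}
\label{cor:proj}For every parabolic projective structure $\sigma$ on $X$ we have $\dim\nu_{\sigma}=h_{\rho_{\sigma}}/(2\chi(\sigma))$. In particular,
\[
\dim\nu_{\sigma}=\frac{1}{2\chi(\sigma)}=\frac{|\mathrm{eu}(X)|}{|\mathrm{eu}(X)|+2\deg\sigma}
\]
if and only if $\rho_{\sigma}$ is injective.
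\end{cor}

\begin{proof}
By (\ref{eq:DD}) we have $h_{\rho_{\sigma}}\le1\le2\chi(\sigma)$. Now apply Theorem \ref{thm:main}.
\end{proof}

The parabolic projective structures on $X$ form a complex affine space $P(X)$. Our next corollary describes the dimension as a function on this space.

\begin{cor}
The equality $\dim\nu_{\sigma}=1/(2\chi(\sigma))$ holds outside a countable union of proper analytic subsets of $P(X)$. The function $\sigma\mapsto\dim\nu_{\sigma}$ is continuous precisely at the structures with injective holonomy.
\end{cor}

\begin{proof}
Normalise $\rho_{\sigma}$ so that it depends holomorphically on $\sigma$. For $1\ne\gamma\in\Gamma$, the analytic set $\{\sigma:\rho_{\sigma}(\gamma)=1\}$ misses the Fuchsian structure. This proves the first assertion.

Let $\theta_{0}$ and $\lambda_{0}$ be as in Proposition \ref{prop:disc}. Since $\nu_{\sigma}$ is the unique $\rho_{\sigma}\theta_{0}$-stationary measure, it is weakly continuous in $\sigma$. By Theorem \ref{thm:known},
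\[
2\lambda_{0}\chi(\sigma)\dim\nu_{\sigma}=\sum_{\gamma\in\Gamma}\theta_{0}(\gamma)\,\mathrm{KL}\left(\rho_{\sigma}(\gamma)\nu_{\sigma}\,\Vert\,\nu_{\sigma}\right).
\]
Relative entropy is lower semicontinuous and $\chi$ is continuous \cite{DD1}, so $\dim\nu_{\sigma}$ is lower semicontinuous. It is at most the continuous function $1/(2\chi)$, and agrees with it on a dense set. Hence it is continuous exactly where the two agree.
\end{proof}

\subsection{The boundary map}

Theorem \ref{thm:main} also determines when the sphere accounts for all bounded harmonic functions on $X_{\rho}$.

\begin{cor}
Let $\rho$ be admissible. The map $B_{\rho}\to(\mathbb{CP}^{1},\nu)$ induced by $\Phi$ is an isomorphism of measure spaces if and only if $h_{\rho}\le2\kappa\chi$. In particular, for every parabolic projective structure with injective holonomy, $\Phi$ is injective on a subset of $\partial\HH^{2}$ of full Lebesgue measure.
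\end{cor}

\begin{proof}
By Proposition \ref{prop:disc} and Theorem \ref{thm:known}, the map is an isomorphism if and only if $\dim\nu=h_{\rho}/(2\chi)$. When $\rho$ is injective we have $B_{\rho}=\partial\HH^{2}$.
\end{proof}

\subsection{About the proof and structure of the paper}

Suppose that $\dim\nu<\min\{\kappa,h/\lambda\}$. Then a typical limit point of the walk can be reached through exponentially many products of length $n$ that are very close to each other. The quotient $g$ of two such products is close to the identity, and maps a subexponential portion of $\nu$ to another such portion.

We have no lower bound on the distance from $g$ to the identity. The main difficulty is that this distance might always be one of the rare scales at which $\nu$ behaves atypically. We deal with this by repeatedly splitting the law of the product into cones around its geometric median. At a suitable stage, the distance between the two products is comparable to the distance from one of them to the median. The latter is independent of the point at which $\nu$ is observed.

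Next we conjugate $g$ by independent products $f$ of length $m=\lfloor\delta n\rfloor$. The conjugates move a typical point to exponentially many positions within a window of $O(m)$ scales, and $\nu$ looks the same near most of these positions. Comparing two nearby positions gives a small-scale limit of $\nu$ which is invariant under a translation. We show separately that such limits are atypical when $\dim\nu<\kappa$. Small-scale limits are handled through the harmonic extension of $\nu$ to $\HH^{3}$. We use neither an inverse theorem for entropy nor the inequality of \cite{OAI,KK}.

Several ingredients have antecedents. Proposition \ref{prop:uniform} is a form of the uniform entropy dimension of \cite{Ho1,HS}, and the bound at every scale is close to \cite[Lemma 13]{BV}. Our magnifications are a smoothed version of the sceneries studied in \cite{Ho2}. Successive refinements reaching arbitrarily small scales appear in \cite{OAI,KK}, with random cuts in place of medians. Spreading out a small element by conjugation is familiar from \cite{BG}. Lemma \ref{lem:sep} passes from separation of maps to separation of their values at a typical point, as is done in \cite{BHR} for affine maps and in \cite{Ra} for polynomials of bounded degree.

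Section \ref{sec:prelim} contains notation and background. In Section \ref{sec:aper} we prove the aperiodicity result. Theorem \ref{thm:walk} is proved in Section \ref{sec:walk}, and Theorem \ref{thm:main} in Section \ref{sec:main}.

\section{\label{sec:prelim}Preliminaries}

\subsection{Basic notations}

Logarithms are natural and balls are closed. Until Section \ref{sec:main} we fix $\theta$ as in Theorem \ref{thm:walk}. The letters $c$ and $C$ denote positive constants which depend at most on $\theta$ and may change between occurrences. We write $a\asymp b$ if $ca\le b\le Ca$. For a real function $F$ and a set $B$, put $\osc(F,B):=\sup_{B}F-\inf_{B}F$.

We identify $\mathbb{CP}^{1}$ with the unit sphere $\Sp\subset\mathbb{R}^{3}$, equipped with the Euclidean distance $|\xi-\zeta|$.

\begin{lem}
\label{lem:cover}There is an absolute constant $C_{0}$ such that, for all $r>0$ and all finite measures $\mu,\mu'$ on $\Sp$,
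\[
\int\frac{\mu'(B(y,3r))}{\mu(B(y,r))}\,d\mu(y)\le C_{0}\,\mu'(\Sp).
\]
\end{lem}

\begin{proof}
The $\mu$-integral of $\mu(B(y,r))^{-1}$ over a set of diameter at most $r$ is at most $1$. A ball of radius $3r$ is covered by boundedly many such sets, so the claim follows from Fubini's theorem.
\end{proof}

\subsection{M\"obius maps}

Regard $\HH^{3}$ as the unit ball with centre $o$. For $\xi\in\Sp$ and $t\ge0$, let $p_{t}(\xi)$ be the point at distance $t$ from $o$ on the ray towards $\xi$. The hyperbolic law of cosines gives
\begin{equation}
e^{d(p_{s}(\xi),p_{t}(\zeta))}\ge\tfrac{1}{8}e^{s+t}|\xi-\zeta|^{2}\quad\text{and}\quad d(p_{t}(\xi),p_{t}(\zeta))\le Ce^{t}|\xi-\zeta|.\label{eq:cos}
\end{equation}
For $g\in G$ choose $g^{+}\in\Sp$ with $go=p_{|g|}(g^{+})$, and set $g^{-}:=(g^{-1})^{+}$. We have the standard estimates
\begin{equation}
|g'(\xi)|\le\frac{Ce^{-|g|}}{|\xi-g^{-}|^{2}}\quad\text{and}\quad|g\xi-g^{+}|\le\frac{Ce^{-|g|}}{|\xi-g^{-}|},\label{eq:contr}
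\end{equation}
as well as the identity
\begin{equation}
|g\xi-g\zeta|^{2}=|g'(\xi)|\,|g'(\zeta)|\,|\xi-\zeta|^{2}.\label{eq:mvt}
\end{equation}

Fix an inner product on the Lie algebra $\mathfrak{g}\cong\mathbb{R}^{6}$, and let $d_{G}$ be the associated left-invariant metric on $G$. Since $\Vert\Ad f^{-1}\Vert\le Ce^{|f|}$,
\begin{equation}
|g|\le Cd_{G}(g,1)\quad\text{and}\quad d_{G}(f^{-1}gf,1)\le Ce^{|f|}d_{G}(g,1).\label{eq:conj}
\end{equation}
If $g\ne1$ is sufficiently close to $1$ and $\zeta_{1},\zeta_{2}$ are its fixed points, possibly equal, then
\begin{equation}
|g\xi-\xi|\asymp d_{G}(g,1)\,|\xi-\zeta_{1}|\,|\xi-\zeta_{2}|\quad\text{for }\xi\in\Sp.\label{eq:disp}
\end{equation}
Indeed, if the unit vector $v\in\mathbb{C}^{2}$ represents $\xi$, then $|g\xi-\xi|\asymp|\det(v,gv)|$. This quadratic form in $v$ has norm comparable to $d_{G}(g,1)$, and it is a product of linear forms vanishing at $\zeta_{1}$ and $\zeta_{2}$.

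\subsection{The setup}

Let $g_{1},g_{2},\dots$ be independent with law $\theta$, and set $u_{n}:=g_{1}\cdots g_{n}$. By Furstenberg's theory (see \cite{BoL}), we have $\lambda>0$, and $u_{n}o$ converges almost surely to a point $Z\in\Sp$. The law $\nu$ of $Z$ is the unique $\theta$-stationary measure, and it has no atoms. If $N$ is a finite stopping time, then $u_{N}^{-1}Z$ has law $\nu$ and is independent of $g_{1},\dots,g_{N}$.

For $u\in\supp\theta^{n}$ we have $\theta^{n}(u)\cdot u\nu\le\nu$, so we may define $\psi_{u}:=d(u\nu)/d\nu$. The Furstenberg entropy is $h_{F}:=\EE\log\psi_{g_{1}}(Z)$. It is positive, because $\nu$ is not invariant. We rely on the following known results.

\begin{thm}
\label{thm:known}In the above setting:
\begin{enumerate}
\item Almost surely, $d(u_{n}o,p_{\lambda n}(Z))=o(n)$.
\item Almost surely, $-\frac{1}{n}\log\theta^{n}(u_{n})\to h$ and $\frac{1}{n}\log\psi_{u_{n}}(Z)\to h_{F}$. Moreover $h_{F}\le h$, with equality if and only if $(\Sp,\nu)$ is the Poisson boundary of $\theta$.
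\item The measure $\nu$ is exact dimensional, of dimension $\alpha:=h_{F}/\lambda$.
\end{enumerate}
\end{thm}

For (1) see \cite{Ka2}. Part (2) is from \cite{De,KV}, and it holds for every equivariant quotient of the Poisson boundary of a walk with finite entropy. In (3), convergence in probability to $h_{F}/\lambda$ is due to Ledrappier \cite{Le}. Almost sure convergence follows from \cite{LL}, applied to $G\cong\mathrm{SO}^{+}(3,1)$.

We shall stop the walk when it reaches a given distance from $o$. For $s\ge0$, let $N_{s}$ be the least $n\ge0$ with $|u_{n}|\ge s$.

\begin{lem}
\label{lem:stop}Let $F$ be $u_{N_{s}}$ or $u_{N_{s}+1}$, and set $x:=F^{-1}Z$. Then the random variables
\[
\sup_{t\ge0}d\left(Fp_{t}(x),p_{s+t}(Z)\right),\qquad s\ge0,
\]
form a tight family.
\end{lem}

\begin{proof}
By (\ref{eq:cos}), for $f\in G$ we have $|fu_{k}|\ge|f|+|u_{k}|+2\log|f^{-}-u_{k}^{+}|-C$. Since $|u_{k}|\to\infty$, $u_{k}^{+}\to Z$, and $\nu$ has no atoms, there is $k_{0}$ such that
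\[
\PP\left(|fu_{k}|\ge|f|+2\text{ for all }k\ge k_{0}\right)\ge1/2\quad\text{for every }f\in G.
\]
Let $I$ be an interval of length $1$. At most $k_{0}$ values of $n$ can satisfy both $|u_{n}|\in I$ and $|u_{n+k}|\ge|u_{n}|+2$ for all $k\ge k_{0}$. Hence $\sum_{n}\PP(|u_{n}|\in I)\le2k_{0}$, and so
\[
\PP\left(|u_{N_{s}}|>s+L\right)\le2k_{0}\sum_{j\ge0}\PP\left(|g_{1}|>L+j\right).
\]
The right-hand side tends to $0$ as $L\to\infty$. Thus $|F|-s$ is tight.

The rays $t\mapsto Fp_{t}(x)$ and $t\mapsto p_{s+t}(Z)$ both end at $Z$, so the distance between them is largest at $t=0$. By (\ref{eq:cos}) and (\ref{eq:contr}), it is at most $\big||F|-s\big|+C|x-F^{-}|^{-1}$. The last term is tight, because $x$ has law $\nu$ and is independent of $F$.
\end{proof}

\subsection{Harmonic extensions}

Harmonic functions on $\HH^{3}$ are taken with respect to the hyperbolic metric. Every positive harmonic function $V$ is an integral of the Poisson kernels $\Pi(p,\xi):=(1-|p|^{2})^{2}/|p-\xi|^{4}$. In particular $\log V$ is $2$-Lipschitz, which we refer to as Harnack's inequality. Note that
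\begin{equation}
\Pi(p_{t}(\zeta),\xi)\asymp e^{2t}\left(1+e^{t}|\zeta-\xi|\right)^{-4}.\label{eq:kernel}
\end{equation}

For a probability measure $\mu$ on $\Sp$ set $U_{\mu}(p):=\int\Pi(p,\xi)\,d\mu(\xi)$, and write $U:=U_{\nu}$. For $g\in G$,
\begin{equation}
U_{g\mu}(gp)=\int\Pi(p,\xi)\,|g'(\xi)|^{-2}\,d\mu(\xi).\label{eq:equiv}
\end{equation}
By (\ref{eq:kernel}) we have $U(p_{t}(x))\asymp\sum_{k\ge0}e^{2t-4k}\nu(B(x,e^{k-t}))$. Exact dimensionality therefore gives
\begin{equation}
\lim_{t\to\infty}\frac{1}{t}\log U(p_{t}(x))=2-\alpha\quad\text{for }\nu\text{-a.e. }x.\label{eq:growth}
\end{equation}
By Harnack's inequality, the convergence also holds in $L^{1}(\nu)$.

Let $\mathfrak{m}_{t}$ be the normalised area on the sphere of radius $t$ about $o$. From (\ref{eq:cos}) and (\ref{eq:kernel}),
\begin{equation}
\int d(p,p_{t}(\xi))\,\Pi(p,\xi)\,d\mathfrak{m}_{t}(p)\le C\quad\text{for all }t\ge0\text{ and }\xi\in\Sp.\label{eq:near}
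\end{equation}

The next lemma says that along a $\mu$-typical ray, no positive harmonic function grows much faster than $U_{\mu}$.

\begin{lem}
\label{lem:info}For every $\eta>0$ there is $L>0$ such that the following holds. Let $\mu$ be a probability measure on $\Sp$, let $V$ be a positive harmonic function, set $\Psi:=V/U_{\mu}$, and let $0\le t<t'$. Then
\[
\mu\left\{ \xi:\Psi(p_{t'}(\xi))>e^{L}\Psi(p_{t}(\xi))\right\} <\eta.
\]
\end{lem}

\begin{proof}
Let $\mathfrak{h}_{p}$ be the harmonic measure of the ball $B(o,t')$ seen from $p$. Choose $(p,p',\xi)$ according to the probability measure $\Pi(p',\xi)\,d\mathfrak{m}_{t}(p)\,d\mathfrak{h}_{p}(p')\,d\mu(\xi)$. Then $\xi$ has law $\mu$. Given $\xi$, the points $p$ and $p'$ have laws $\Pi(\cdot,\xi)\mathfrak{m}_{t}$ and $\Pi(\cdot,\xi)\mathfrak{m}_{t'}$. Moreover,
\[
\EE\frac{\Psi(p')}{\Psi(p)}=\iint\frac{V(p')}{\Psi(p)}\,d\mathfrak{h}_{p}(p')\,d\mathfrak{m}_{t}(p)=\int U_{\mu}\,d\mathfrak{m}_{t}=1.
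\]
The lemma now follows from Markov's inequality, (\ref{eq:near}), and the fact that $\log\Psi$ is $4$-Lipschitz.
\end{proof}

Let $\mathcal{H}$ be the set of positive harmonic functions $V$ with $V(o)=1$. With locally uniform convergence, it is a compact metrisable space. For $V\in\mathcal{H}$ and $T>0$ define
\[
I_{T}(\mu,V):=\int U_{\mu}\log\frac{U_{\mu}}{V}\,d\mathfrak{m}_{T}\ge0.
\]
By (\ref{eq:near}) and Harnack's inequality,
\begin{equation}
I_{T}(\mu,V)=\int\log\frac{U_{\mu}}{V}(p_{T}(\xi))\,d\mu(\xi)+O(1).\label{eq:IT}
\end{equation}

\begin{lem}
\label{lem:LP}For all $R\ge1$ and $\epsilon>0$ there is $C_{R,\epsilon}>0$ such that, for all $\mu$, $V$ and $T$ as above,
\[
\sum_{t\in\mathbb{Z},\;0\le t\le T-R-1}\mu\left\{ \xi:\osc\Big(\log\frac{U_{\mu}}{V},B(p_{t}(\xi),R)\Big)>\epsilon\right\} \le C_{R,\epsilon}\,I_{T}(\mu,V).
\]
If $V=U$ and $\mu\le K\nu$, then the sum over all integers $t\ge0$ is at most $C_{R,\epsilon}\log K$.
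\end{lem}

\begin{proof}
Set $\ell:=\log(U_{\mu}/V)$. Since $U_{\mu}$ and $V$ are harmonic, $\Delta(U_{\mu}\ell)=U_{\mu}|\nabla\ell|^{2}$. Also $\ell(o)=0$, so Green's formula gives
\[
I_{T}(\mu,V)=\int\int_{B(o,T)}\mathcal{G}(p)\,\Pi(p,\xi)\,|\nabla\ell(p)|^{2}\,d\mathrm{vol}(p)\,d\mu(\xi),
\]
where $\mathcal{G}(p)=(\coth d(o,p)-\coth T)/(4\pi)$. We have $\mathcal{G}(p)\ge ce^{-2d(o,p)}$ when $d(o,p)\le T-1$. As $\Pi(p_{t}(\xi),\xi)=e^{2t}$, it follows that $\mathcal{G}(p)\Pi(p,\xi)\ge ce^{-4R}$ on $B(p_{t}(\xi),R)$ for each $t$ in the sum.

For fixed $\xi$, every point lies in at most $2R+1$ of these balls. Moreover, by the Poincar\'e inequality, a $4$-Lipschitz function whose oscillation on such a ball exceeds $\epsilon$ has Dirichlet energy on it bounded below in terms of $R$ and $\epsilon$. This proves the first assertion. For the second, note that $I_{T}(\mu,U)\le\log K$ for all $T$.
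\end{proof}

\subsection{Magnifications}

We also use upper half-space coordinates $(z,y)\in\mathbb{C}\times\mathbb{R}_{>0}$ on $\HH^{3}$, with $o=(0,1)$. Let $\mathsf{a}_{t},\mathsf{n}_{v}\in G$ be the maps $z\mapsto e^{-t}z$ and $z\mapsto z+v$. For $x\in\Sp$ choose, measurably in $x$, a rotation $\mathsf{k}_{x}$ about $o$ sending the boundary point $0$ to $x$. Set $\phi_{x,t}:=\mathsf{k}_{x}\mathsf{a}_{t}$, so that $\phi_{x,t}o=p_{t}(x)$.

For $V\in\mathcal{H}$ and $g\in G$ write $V^{g}:=(V\circ g)/V(go)\in\mathcal{H}$. We call $V_{x,t}:=V^{\phi_{x,t}}$ the magnification of $V$ at the point $x$ and depth $t$. Observe that
\begin{equation}
U_{x,t}(0,e^{\tau})=\frac{U(p_{t-\tau}(x))}{U(p_{t}(x))}\quad\text{for }0\le\tau\le t.\label{eq:up}
\end{equation}

\section{\label{sec:aper}An aperiodicity result}

Let $\mathcal{P}$ be the set of $V\in\mathcal{H}$ such that $V\circ\mathsf{n}_{v}=V$ for some $v\in\mathbb{C}$ with $0<|v|\le1$. Replacing $v$ by a multiple, we can always take $1/2\le|v|\le1$. Hence $\mathcal{P}$ is compact. This section is devoted to the following theorem.

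\begin{thm}
\label{thm:aper}Suppose that $\alpha<\kappa$. Then for every $\eta>0$ there is an open set $\mathcal{O}\subset\mathcal{H}$ containing $\mathcal{P}$ such that $\nu\{x:U_{x,t}\in\mathcal{O}\}<\eta$ for all sufficiently large $t$.
\end{thm}

It is essential that the bound holds at every large depth, and not just on average. We prepare for the proof in the next two subsections.

\subsection{Uniform growth}

For $\tau>0$ and $t\ge0$ set
\[
b_{t}^{\tau}(x):=\frac{1}{\tau}\log\frac{U(p_{t+\tau}(x))}{U(p_{t}(x))}\in[-2,2].
\]

\begin{prop}
\label{prop:uniform}We have $\lim_{\tau\to\infty}\sup_{t\ge0}\int|b_{t}^{\tau}-(2-\alpha)|\,d\nu=0$.
\end{prop}

\begin{proof}
Let $s,t\ge0$, and set $F:=u_{N_{s}}$ and $x:=F^{-1}Z$. Conditionally on $F$, apply Lemma \ref{lem:info} with $\mu=\nu$ and $V=U\circ F$. Together with Lemma \ref{lem:stop} and Harnack's inequality, this shows that the positive part of $\tau b_{s+t}^{\tau}(Z)-\tau b_{t}^{\tau}(x)$ is tight, uniformly in $s$, $t$ and $\tau$. Consequently
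\begin{equation}
\EE\left(b_{s+t}^{\tau}(Z)-b_{t}^{\tau}(x)\right)^{+}\le\epsilon(\tau),\label{eq:mono}
\end{equation}
where $\epsilon(\tau)\to0$ as $\tau\to\infty$, independently of $s$ and $t$.

Taking $t=0$ and using (\ref{eq:growth}), we get $\sup_{s}\int(b_{s}^{\tau}-(2-\alpha))^{+}d\nu\to0$. For general $t$, (\ref{eq:mono}) gives $\int b_{t}^{\tau}\,d\nu\ge\int b_{s+t}^{\tau}\,d\nu-\epsilon(\tau)$. Average this over $s=0,\tau,\dots,(k-1)\tau$ and let $k\to\infty$. The sum telescopes, so (\ref{eq:growth}) yields $\int b_{t}^{\tau}\,d\nu\ge2-\alpha-\epsilon(\tau)$. The two bounds imply the proposition.
\end{proof}

\subsection{Periodic functions and circles}

\begin{lem}
\label{lem:per}There is $c>0$ such that $V(0,y)\ge c/y$ for all $V\in\mathcal{P}$ and $y\ge1$.
\end{lem}

\begin{proof}
Let $v$ be a period of $V$ with $1/2\le|v|\le1$, and set $k:=\lfloor y\rfloor$. Considering separately the cases $|\xi|\le2y$ and $|\xi|>2y$, we find that
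\[
\sum_{j=0}^{k-1}\frac{1}{(|\xi-jv|^{2}+1)^{2}}\le Cy^{2}\cdot\frac{y^{2}}{(|\xi|^{2}+y^{2})^{2}}\quad\text{for }\xi\in\mathbb{C}.
\]
In half-space coordinates the Poisson kernels are multiples of $y^{2}(|z-\xi|^{2}+y^{2})^{-2}$ and of $y^{2}$. Integrating against the measure representing $V$, we obtain $k=\sum_{j<k}V(jv,1)\le Cy^{2}V(0,y)$.
\end{proof}

\begin{lem}
\label{lem:circles}If $\kappa=2$, then $\nu$ is not carried by the union of two distinct intersecting circles.
\end{lem}

\begin{proof}
Suppose otherwise. As $\nu$ has no atoms, no other circle has positive measure. For $g\in\supp\theta$ and a circle $S$ we have $\nu(gS)\ge\theta(g)\nu(S)$. Thus $g$ permutes the circles of positive measure. If there is one such circle, it is invariant. If there are two, their intersection is a nonempty finite invariant set. Both possibilities are excluded.
\end{proof}

\subsection{Proof of the aperiodicity result}

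\begin{proof}[Proof of Theorem \ref{thm:aper}]
Suppose that the conclusion fails for some $\eta>0$. Then there are $t_{i}\to\infty$ and sets $X_{i}\subset\Sp$ with $\nu(X_{i})\ge\eta$, such that $U_{x,t_{i}}$ is within distance $1/i$ of $\mathcal{P}$ for $x\in X_{i}$.

Assume first that $\alpha<1$, and let $\tau$ be large. By Proposition \ref{prop:uniform} and (\ref{eq:up}), for large $i$ there is $x_{i}\in X_{i}$ with $U_{x_{i},t_{i}}(0,e^{\tau})\le e^{-(3-\alpha)\tau/2}$. Any limit of these functions lies in $\mathcal{P}$. Since $(3-\alpha)/2>1$, this contradicts Lemma \ref{lem:per}.

For the rest of the proof assume that $1\le\alpha<2$, so that $\kappa=2$. Fix a finite set $\Sigma\subset\supp\theta$ whose elements have no common fixed point in $\Sp$. We regard elements of $\mathfrak{g}$ as holomorphic vector fields on $\Sp$.

We first construct periodic functions which resemble $U$ over many scales. Let $F$ and $x$ be as in Lemma \ref{lem:stop}. The variables $\log U^{F}(p_{\tau}(x))$ and $\tau b_{s}^{\tau}(Z)$ are bounded by $2\tau$ in absolute value, and their difference is tight. So by (\ref{eq:IT}) and Proposition \ref{prop:uniform},
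\[
\EE\,I_{\tau}(\nu,U^{F})=o(\tau)\quad\text{as }\tau\to\infty,\text{ uniformly in }s.
\]
This holds for both $F=u_{N_{s}}$ and $F=u_{N_{s}+1}$. Hence there are $L>0$ and $\epsilon(\tau)\to0$ such that, with probability greater than $1-\eta$, the element $F=u_{N_{s}}$ satisfies
\[
d(Fo,p_{s}(Z))\le L\quad\text{and}\quad I_{\tau}(\nu,U^{Fg})\le\epsilon(\tau)\tau\text{ for all }g\in\Sigma\cup\{1\}.
\]

Fix $\tau$, take $s=t_{i}-\tau$, and choose such an outcome with $Z\in X_{i}$. The element $q_{i}:=\phi_{Z,s}^{-1}F$ satisfies $|q_{i}|\le L$, and $U^{F}=(U_{Z,t_{i}})^{\mathsf{a}_{-\tau}q_{i}}$. Let $i\to\infty$ along a subsequence. We obtain $V_{\tau}\in\mathcal{H}$ with
\begin{equation}
I_{\tau}(\nu,V_{\tau}^{g})\le\epsilon(\tau)\tau\quad\text{for }g\in\Sigma\cup\{1\},\label{eq:small}
\end{equation}
which is invariant under $q^{-1}\mathsf{n}_{e^{-\tau}v}q$ for some $|q|\le L$ and $1/2\le|v|\le1$. This element equals $\exp(e^{-\tau}Y_{\tau})$, where $Y_{\tau}$ belongs to a compact set of nonzero nilpotent elements of $\mathfrak{g}$ which does not depend on $\tau$.

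Now let $\tau\to\infty$ along a sequence for which $Y_{\tau}\to Y$. The field $Y$ has a double zero at some $\zeta\in\Sp$. Choose $g\in\Sigma$ with $g\zeta\ne\zeta$, and set $Y':=\Ad(g^{-1})Y$ and $Y_{\tau}':=\Ad(g^{-1})Y_{\tau}$. Note that $V_{\tau}^{g}$ is invariant under $\exp(e^{-\tau}Y_{\tau}')$. In a coordinate with $\zeta=0$ and $g^{-1}\zeta=\infty$, the quotient $Y/Y'$ is a multiple of $z^{2}$. Thus $Y$ and $Y'$ are linearly independent over $\mathbb{R}$ outside two intersecting circles. By Lemma \ref{lem:circles}, there is a compact set $\Xi$ with $\nu(\Xi)>0$ on which they are independent.

Since $\alpha<2$, Proposition \ref{prop:uniform} and (\ref{eq:up}) give $y_{0}>1$ such that
\[
\nu\left\{ x\in\Xi:U_{x,j}(0,y_{0})\le1/2\right\} \ge\nu(\Xi)/2\quad\text{for all }j\ge\log y_{0}.
\]
By (\ref{eq:small}) and Lemma \ref{lem:LP}, we can therefore choose $x_{\tau}\in\Xi$ and integers $j_{\tau}\in[\tau/3,2\tau/3]$ with the following properties. First, $U_{x_{\tau},j_{\tau}}(0,y_{0})\le1/2$. Second, for every $R$, the oscillations of $\log(U/V_{\tau})$ and $\log(U/V_{\tau}^{g})$ on $B(p_{j_{\tau}}(x_{\tau}),R)$ tend to $0$. Along a subsequence, the rotations $\mathsf{k}_{x_{\tau}}$ converge, and the magnifications of $U$, $V_{\tau}$ and $V_{\tau}^{g}$ at $(x_{\tau},j_{\tau})$ tend to a common limit $V$. It satisfies $V(0,y_{0})\le1/2$.

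Write $\phi_{\tau}:=\phi_{x_{\tau},j_{\tau}}$. As $j_{\tau}\to\infty$, the fields $e^{-j_{\tau}}\Ad(\phi_{\tau}^{-1})Y_{\tau}$ and $e^{-j_{\tau}}\Ad(\phi_{\tau}^{-1})Y_{\tau}'$ converge to constant fields $w\,\partial_{z}$ and $w'\partial_{z}$. By the choice of $\Xi$, the numbers $w,w'$ are independent over $\mathbb{R}$. Since $e^{j_{\tau}-\tau}\to0$, every $\mathsf{n}_{aw}$ with $a\in\mathbb{R}$ is a limit of powers of $\phi_{\tau}^{-1}\exp(e^{-\tau}Y_{\tau})\phi_{\tau}$, and so it preserves $V$. The same holds for $w'$. Hence $V$ depends only on $y$.

A positive harmonic function of $y$ alone has the form $a+by^{2}$ with $a,b\ge0$. Thus $V(0,y_{0})\ge V(o)=1$, which is a contradiction.
\end{proof}

\section{\label{sec:walk}Proof of the formula for random walks}

\subsection{An approximate symmetry at a typical scale}

The following proposition is the only place where a loss of entropy is used. The sets $E_{m}(r)$ in it are prescribed in advance, and may depend on the scale $r$ in an arbitrary way.

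\begin{prop}
\label{prop:pair}Suppose that $h_{F}<h$. For $m\ge1$ and $r>0$ let $E_{m}(r)\subset G\times\Sp$ be Borel sets such that, when $m$ is large, $\theta^{m}\times\nu(E_{m}(r))\ge0.99$ for all $r$. Then for all large $m$ there are $0<r\le4e^{-3\lambda m}$, $g\in G$, $K=e^{o(m)}$, and a probability measure $Q$ carried by $E_{m}(r)$, such that:
\begin{enumerate}
\item $r/2\le d_{G}(g,1)\le3r$;
\item both $Q$ and its image under $(f,x)\mapsto(f,f^{-1}gfx)$ are at most $K\cdot\theta^{m}\times\nu$.
\end{enumerate}
\end{prop}

\begin{proof}
Partition the unit sphere of $\mathfrak{g}$ into finitely many Borel sets of diameter less than $1/100$. We refer to these sets, together with $\{0\}$, as labels, and denote their number by $M$. Set $\Delta:=h-h_{F}$, fix $0<\delta<1$ with $\delta(18\lambda+\log M)<\Delta/2$, and let $n:=\lceil m/\delta\rceil$. All limits below are taken as $m\to\infty$.

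Put
\[
u:=u_{n},\qquad f:=g_{n+1}\cdots g_{n+m},\qquad x:=(uf)^{-1}Z.
\]
These are independent, with laws $\theta^{n}$, $\theta^{m}$ and $\nu$. For $A\subset\supp\theta^{n}$ let $\theta_{A}$ be $\theta^{n}$ conditioned on $A$. Given $f$ and the event $u\in A$, the law of $Z$ has density $\psi_{A,f}:=\sum_{w\in A}\theta_{A}(w)\psi_{wf}$ with respect to $\nu$. For a partition $\mathcal{A}$ of $\supp\theta^{n}$, let $\mathcal{A}(u)$ be the atom containing $u$, and set
\[
i_{\mathcal{A}}:=\log\frac{\psi_{uf}(Z)}{\psi_{\mathcal{A}(u),f}(Z)}.
\]
Its expectation is the conditional mutual information $I(u;Z\mid\mathcal{A}(u),f)$, which can only decrease when $\mathcal{A}$ is refined. Since $\EE e^{-i_{\mathcal{A}}}\le1$, the negative part of $i_{\mathcal{A}}$ has expectation at most $1$.

\emph{The initial partition.} Choose a maximal $e^{-3\lambda m}$-separated subset of $(G,d_{G})$, whose points we call centres. Assign each element of $\supp\theta^{n}$ to a closest centre, and let $\mathcal{A}_{0}$ be the resulting partition. We claim that
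\begin{equation}
I(u;Z\mid\mathcal{A}_{0}(u),f)=o(n).\label{eq:info}
\end{equation}

Let $\epsilon>0$ be small, set $N:=n+m$, and let $\bar{u}$ be the centre of $\mathcal{A}_{0}(u)$. The ball $B:=B((\bar{u}f)^{+},e^{-(\lambda-\epsilon)N})$ is determined by $\mathcal{A}_{0}(u)$ and $f$. With probability tending to $1$ we have $|f|\le2\lambda m$, and then $d(\bar{u}fo,ufo)\le1$ by (\ref{eq:conj}). So by Theorem \ref{thm:known} and (\ref{eq:cos}), with probability tending to $1$,
\[
Z\in B,\qquad\nu(B)\le e^{-(h_{F}-3\epsilon)N},\qquad\psi_{uf}(Z)\le e^{(h_{F}+\epsilon)N}.
\]
Conditioning on $\mathcal{A}_{0}(u)$ and $f$, we see that the first two properties occur together with $\psi_{\mathcal{A}_{0}(u),f}(Z)\le e^{(h_{F}-4\epsilon)N}$ with probability at most $e^{-\epsilon N}$. Hence $i_{\mathcal{A}_{0}}^{+}/n\to0$ in probability. These variables are uniformly integrable, because $H(\theta)<\infty$ and
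\[
i_{\mathcal{A}_{0}}\le-\log\theta^{n}(u)\le-\sum_{k=1}^{n}\log\theta(g_{k}).
\]
This proves (\ref{eq:info}).

\emph{Splitting around medians.} On each atom of $\mathcal{A}_{0}$ use the coordinate $\Lambda(w):=\log(\bar{w}^{-1}w)\in\mathfrak{g}$, where $\bar{w}$ is the centre of the atom. It is bi-Lipschitz for $d_{G}$, with constant $1+o(1)$. We define successive refinements $\mathcal{A}_{1},\dots,\mathcal{A}_{m}$ as follows. For $A\in\mathcal{A}_{s}$, let $b_{A}\in\mathfrak{g}$ minimise $b\mapsto\sum_{w\in A}\theta_{A}(w)|\Lambda(w)-b|$. For $w\in A$ set
\[
r_{s}(w):=|\Lambda(w)-b_{A}|\quad\text{and}\quad\mathbf{e}_{s}(w):=\frac{\Lambda(w)-b_{A}}{r_{s}(w)},
\]
with $\mathbf{e}_{s}(w):=0$ if $r_{s}(w)=0$. Obtain $\mathcal{A}_{s+1}$ by splitting each $A$ according to the label containing $\mathbf{e}_{s}(w)$. The first order condition at the minimum gives
\begin{equation}
\Big|\sum_{w\in A}\theta_{A}(w)\mathbf{e}_{s}(w)\Big|\le\theta_{A}\{r_{s}=0\}\le\max_{w\in A}\theta_{A}(w).\label{eq:median}
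\end{equation}

By (\ref{eq:info}) and the chain rule, there is $0\le s<m$ with
\begin{equation}
I(\mathcal{A}_{s+1}(u);Z\mid\mathcal{A}_{s}(u),f)=o(1).\label{eq:stage}
\end{equation}
Fix this $s$ and write $A:=\mathcal{A}_{s}(u)$. Since $\EE i_{\mathcal{A}_{s}}^{+}=o(n)$, there is $K_{0}=e^{o(m)}$ with
\begin{equation}
\PP\left(\psi_{uf}(Z)\le K_{0}\psi_{A,f}(Z)\right)\to1.\label{eq:dens}
\end{equation}

We next check that $\theta_{A}$ is diffuse. Let $\epsilon>0$ be small compared with $\Delta$. By exact dimensionality, there are at most $e^{(h_{F}+\epsilon)n}$ balls of radius $e^{-\lambda n}$ whose union contains $Z$ with probability tending to $1$. By Theorem \ref{thm:known}(1), with probability tending to $1$ the point $uo$ then lies in one of equally many fixed balls of radius $\epsilon n$ in $\HH^{3}$. Comparing Haar volumes, each of these balls accounts for at most $Ce^{2\epsilon n+18\lambda m}$ atoms of $\mathcal{A}_{0}$. Each atom of $\mathcal{A}_{0}$ splits into at most $M^{m}$ atoms of $\mathcal{A}_{s}$. By the choice of $\delta$, it follows that with probability tending to $1$ the atom $A$ belongs to a fixed family of at most $e^{(h-\Delta/3)n}$ atoms. Hence $\PP(\theta^{n}(A)\ge e^{-(h-\Delta/4)n})\to1$. By Theorem \ref{thm:known}(2), this implies that $\theta_{A}(u)\to0$ in probability, and so
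\begin{equation}
\Big(\EE\max_{w\in A}\theta_{A}(w)\Big)^{2}\le\EE\sum_{w\in A}\theta_{A}(w)^{2}=\EE\,\theta_{A}(u)\to0.\label{eq:diffuse}
\end{equation}

\emph{Choosing a pair.} Let $u'$ be a conditionally independent copy of $u$ given $(A,f,Z)$. The joint law of $(u,u',f,Z)$ is
\begin{equation}
\theta^{n}(A)\theta_{A}(u)\theta_{A}(u')\cdot\theta^{m}(f)\,\frac{\psi_{uf}(z)\psi_{u'f}(z)}{\psi_{A,f}(z)}\,d\nu(z).\label{eq:joint}
\end{equation}
Recall that $f$ is independent of $u$. By (\ref{eq:stage}) and Pinsker's inequality, the law of the label of $\mathbf{e}_{s}(u)$ given $(A,f,Z)$ and its law given $A$ are at expected total variation distance $o(1)$. Together with (\ref{eq:median}) and (\ref{eq:diffuse}), this gives
\[
\EE\langle\mathbf{e}_{s}(u),\mathbf{e}_{s}(u')\rangle=\EE\big|\EE(\mathbf{e}_{s}(u)\mid A,f,Z)\big|^{2}\le(2/100)^{2}+o(1).
\]
Applying Markov's inequality to $1+\langle\mathbf{e}_{s}(u),\mathbf{e}_{s}(u')\rangle$, we find that the inner product exceeds $1/2$ with probability less than $0.67$. Also, $\PP(r_{s}(u)=0)\to0$. By symmetry, with probability at least $0.16$,
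\begin{equation}
\langle\mathbf{e}_{s}(u),\mathbf{e}_{s}(u')\rangle\le1/2\quad\text{and}\quad r_{s}(u)\ge r_{s}(u')>0.\label{eq:angle}
\end{equation}
On this event $|\Lambda(u)-\Lambda(u')|$ lies between $\frac{\sqrt{3}}{2}r_{s}(u)$ and $2r_{s}(u)$. Hence
\[
r_{s}(u)/2\le d_{G}(u,u')\le3r_{s}(u).
\]

Let $\mathcal{E}$ be the event that (\ref{eq:angle}) holds, that $(f,x)\in E_{m}(r_{s}(u))$, and that $\psi_{uf}(Z)$ and $\psi_{u'f}(Z)$ are both at most $K_{0}\psi_{A,f}(Z)$. Since $r_{s}(u)$ is independent of $(f,x)$, the second requirement removes probability at most $0.01$. So by (\ref{eq:dens}), we have $\PP(\mathcal{E})\ge1/10$.

The weights $\theta^{n}(A)\theta_{A}(u)\theta_{A}(u')$ in (\ref{eq:joint}) sum to $1$. We can therefore fix a pair $(u,u')$ for which the measure
\[
1_{\mathcal{E}}\cdot\theta^{m}(f)\,\frac{\psi_{uf}(z)\psi_{u'f}(z)}{\psi_{A,f}(z)}\,d\nu(z)
\]
in the variables $(f,z)$ has mass at least $1/10$. This measure is bounded both by $K_{0}\theta^{m}(f)\,d(uf\nu)(z)$ and by $K_{0}\theta^{m}(f)\,d(u'f\nu)(z)$. Let $Q$ be its normalised image under $(f,z)\mapsto(f,(uf)^{-1}z)$. Since $d_{G}(u,u')\le2e^{-3\lambda m}$, the proposition holds with $g:=(u')^{-1}u$, $r:=r_{s}(u)$ and $K:=10K_{0}$.
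\end{proof}

\subsection{Separation of conjugates}

Set $\beta:=\lambda/10$.

\begin{lem}
\label{lem:frost}There are $c_{0}>0$ and sets $\mathcal{F}_{m}\subset G$ and $S_{m}\subset\Sp$, with $\theta^{m}(\mathcal{F}_{m})\to1$ and $\nu(S_{m})\to1$, such that the following holds for large $m$. We have $9\beta m\le|f|\le11\beta m$ for $f\in\mathcal{F}_{m}$, and for every ball $B\subset\Sp$ of radius $2e^{-\beta m}$,
\[
\nu(S_{m}\cap B)\le e^{-c_{0}m}\quad\text{and}\quad\theta^{m}\{f\in\mathcal{F}_{m}:f^{\pm}\in B\}\le e^{-c_{0}m}.
\]
\end{lem}

\begin{proof}
Let $S_{m}$ be the set of $x$ with $\nu(B(x,6e^{-\beta m}))\le e^{-\alpha\beta m/2}$. Since $\alpha>0$, we have $\nu(S_{m})\to1$. Every ball of radius $3e^{-\beta m}$ meets $S_{m}$ in measure at most $e^{-\alpha\beta m/2}$.

Let $\mathcal{F}_{m}^{+}$ be the set of $f$ such that $f\nu(S_{m}\cap B(f^{+},e^{-\beta m}))\ge1/2$. Since $\nu$ is stationary and has no atoms, (\ref{eq:contr}) gives $\theta^{m}(\mathcal{F}_{m}^{+})\to1$. By stationarity again,
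\[
\theta^{m}\{f\in\mathcal{F}_{m}^{+}:f^{+}\in B\}\le2e^{-\alpha\beta m/2}.
\]
The image of $\theta$ under inversion also satisfies our assumptions. The same argument applied to it gives a corresponding set $\mathcal{F}_{m}^{-}$ for the points $f^{-}$. Let $\mathcal{F}_{m}$ consist of those $f\in\mathcal{F}_{m}^{+}\cap\mathcal{F}_{m}^{-}$ with $9\beta m\le|f|\le11\beta m$.
\end{proof}

\begin{lem}
\label{lem:sep}Let $m$ be large, let $0<r\le4e^{-30\beta m}$, and let $g\in G$ satisfy $r/2\le d_{G}(g,1)\le3r$. Write $T_{f}:=f^{-1}gf$, and let $\mathcal{F}$ be the set of $f\in\mathcal{F}_{m}$ such that $f^{+}$ is at distance at least $e^{-\beta m}$ from the fixed points of $g$. Then $d_{G}(T_{f},1)\le Cre^{11\beta m}$ for $f\in\mathcal{F}$, and
\[
\theta^{m}\times\theta^{m}\times\nu\left\{ (f,\tilde{f},x)\in\mathcal{F}\times\mathcal{F}\times S_{m}:|T_{f}x-T_{\tilde{f}}x|\le re^{2\beta m}\right\} \le3e^{-c_{0}m}.
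\]
\end{lem}

\begin{proof}
The first assertion follows from (\ref{eq:conj}). In particular, $d_{G}(T_{f},1)\le Ce^{-19\beta m}$.

By Lemma \ref{lem:frost}, the pairs $f,\tilde{f}\in\mathcal{F}$ with $|f^{-}-\tilde{f}^{-}|\le2e^{-\beta m}$ have mass at most $e^{-c_{0}m}$. Consider any other pair. Let $\zeta$ be a fixed point of $g$ and set $\xi:=\tilde{f}^{-1}\zeta$, so that $T_{\tilde{f}}\xi=\xi$. By (\ref{eq:contr}) applied to $\tilde{f}^{-1}$, we have $|\xi-\tilde{f}^{-}|\le Ce^{-8\beta m}$. Hence both $\xi$ and $T_{f}\xi$ are at distance at least $e^{-\beta m}$ from $f^{-}$. Using (\ref{eq:contr}) again,
\[
|f'(\xi)|,\ |f'(T_{f}\xi)|\le Ce^{-7\beta m}\quad\text{and}\quad|f\xi-f^{+}|\le Ce^{-8\beta m}.
\]
Since $f\in\mathcal{F}$, (\ref{eq:disp}) gives $|gf\xi-f\xi|\ge cre^{-2\beta m}$. As $gf\xi=fT_{f}\xi$, we deduce from (\ref{eq:mvt}) that $|T_{f}\xi-\xi|\ge cre^{5\beta m}$.

Therefore $T:=T_{\tilde{f}}^{-1}T_{f}$ satisfies $d_{G}(T,1)\ge cre^{5\beta m}$. If $x$ is at distance at least $e^{-\beta m}$ from the fixed points of $T$, then by (\ref{eq:disp}),
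\[
|T_{f}x-T_{\tilde{f}}x|\asymp|Tx-x|\ge cre^{3\beta m}.
\]
The remaining points $x\in S_{m}$ have mass at most $2e^{-c_{0}m}$.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem \ref{thm:walk}]
By Theorem \ref{thm:known} we have $\alpha\le h/\lambda$. Also $\alpha\le\kappa$, since an invariant circle carries the unique stationary measure. Suppose, for a contradiction, that $\alpha<\kappa$ and $h_{F}<h$.

With $C_{0}$ and $c_{0}$ as in Lemmas \ref{lem:cover} and \ref{lem:frost}, set
\[
c_{1}:=\frac{c_{0}}{30\beta}\quad\text{and}\quad\eta:=\frac{c_{1}^{2}}{8C_{0}}.
\]
Let $\mathcal{O}$ be given by Theorem \ref{thm:aper} with $\eta/200$ in place of $\eta$. For $0<r\le4e^{-30\beta m}$ define
\[
J:=J_{m}(r):=\left\{ t\in\mathbb{Z}:re^{\beta m}\le e^{-t}\le re^{12\beta m}\right\} .
\]
Then $|J|=11\beta m+O(1)$, and $\min J\to\infty$ as $m\to\infty$, uniformly in $r$. Let $E_{m}(r)$ be the set of $(f,x)\in\mathcal{F}_{m}\times S_{m}$ such that $U_{x,t}\in\mathcal{O}$ for at most $\eta|J|$ values of $t\in J$. For larger $r$ put $E_{m}(r):=G\times\Sp$. By Markov's inequality, these sets satisfy the hypothesis of Proposition \ref{prop:pair}.

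Let $r,g,K,Q$ be given by that proposition, where we may assume that $K\ge m$. Let $T_{f}$ and $\mathcal{F}$ be as in Lemma \ref{lem:sep}. We have $Q\{f\notin\mathcal{F}\}\le2Ke^{-c_{0}m}\to0$. After conditioning and doubling $K$, we may assume that $Q$ is carried by $\mathcal{F}\times S_{m}$.

From now on $(f,x)$ has law $Q$, and $t$ is uniform in $J$ and independent of $(f,x)$. By the definition of $E_{m}(r)$,
\begin{equation}
\PP(U_{x,t}\in\mathcal{O})\le\eta.\label{eq:typ}
\end{equation}
Write $x':=T_{f}x$, and let $\mu_{x}$ be the conditional law of $x'$ given $x$.

\emph{The measures $\mu_{x}$ branch at many depths.} Let $q\le K$ be the density of $Q$ with respect to $\theta^{m}\times\nu$, and set $\bar{q}(x):=\int q(f,x)\,d\theta^{m}(f)$. Note that $\PP(\bar{q}(x)<1/K)\le1/K$. Let $\tilde{f}$ be a conditionally independent copy of $f$ given $x$. The density of $(f,\tilde{f},x)$ with respect to $\theta^{m}\times\theta^{m}\times\nu$ is $q(f,x)q(\tilde{f},x)/\bar{q}(x)$, which is at most $K^{3}$ where $\bar{q}\ge1/K$. Since $K=e^{o(m)}$, Lemma \ref{lem:sep} and Markov's inequality give
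\[
\PP\left(\mu_{x}(B(x',re^{2\beta m}))\le e^{-c_{0}m/2}\right)\to1.
\]
On the other hand, the support of $\mu_{x}$ has diameter at most $Cre^{11\beta m}$. Set
\[
D:=\frac{\mu_{x}(B(x',e^{-t}))}{\mu_{x}(B(x',e^{-t-1}))}\ge1.
\]
Telescoping over $t\in J$ shows that $\EE\log D\ge c_{1}$ for large $m$. By Lemma \ref{lem:cover}, we have $\EE(\log D)^{2}\le\EE D\le C_{0}$. The Paley--Zygmund inequality now gives
\begin{equation}
\PP(\log D\ge c_{1}/2)\ge2\eta.\label{eq:branch}
\end{equation}

\emph{The maps $T_{f}$ preserve most magnifications.} Given $R\ge1$, call $(f,x,t)$ regular if
\[
\osc\Big(\log\frac{U\circ T_{f}}{U},B(p_{t}(x),R)\Big)\le\frac{1}{R}.
\]
We claim that for fixed $R$, the triple is regular with probability tending to $1$. Let $Q_{f}$ be the conditional law of $x$ given $f$. With probability at least $1-1/K$ we have $Q(\{f\}\times\Sp)\ge\theta^{m}(f)/K$, and then $Q_{f}$ and $T_{f}Q_{f}$ are both at most $K^{2}\nu$. Write
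\[
\frac{U\circ T_{f}}{U}=\Big(\frac{U}{U_{T_{f}Q_{f}}}\circ T_{f}\Big)\cdot\frac{U_{T_{f}Q_{f}}\circ T_{f}}{U_{Q_{f}}}\cdot\frac{U_{Q_{f}}}{U}.
\]
Since $T_{f}\to1$ uniformly in $f\in\mathcal{F}$, the middle factor tends to $1$ uniformly on $\HH^{3}$ by (\ref{eq:equiv}). Moreover $d(T_{f}p_{t}(x),p_{t}(x'))\le|T_{f}|$, so $T_{f}$ maps $B(p_{t}(x),R)$ into $B(p_{t}(x'),R+1)$. Apply Lemma \ref{lem:LP} to $Q_{f}$ and to $T_{f}Q_{f}$, with radius $R+1$ and $\epsilon=1/(3R)$. It shows that the logarithm of each outer factor has oscillation at most $1/(3R)$, except with probability $O_{R}(|J|^{-1}\log K)=o(1)$. This proves the claim.

We may thus let $R=R_{m}$ tend to infinity so slowly that the triple is still regular with probability tending to $1$.

\emph{Producing a period.} Let $\mu_{x,t}'\le\mu_{x}$ be the part of $\mu_{x}$ coming from those $f$ for which $(f,x,t)$ is not regular. By Lemma \ref{lem:cover},
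\[
\EE\frac{\mu_{x,t}'(B(x',e^{-t}))}{\mu_{x}(B(x',e^{-t}))}\le C_{0}\,\EE\,\mu_{x,t}'(\Sp)\to0.
\]
Combine this with (\ref{eq:typ}) and (\ref{eq:branch}). For large $m$, we obtain a regular triple $(f,x,t)$ with $U_{x,t}\notin\mathcal{O}$, such that
\[
\mu_{x,t}'(B(x',e^{-t}))<(1-e^{-c_{1}/2})\,\mu_{x}(B(x',e^{-t}))\le\mu_{x}\left(B(x',e^{-t})\setminus B(x',e^{-t-1})\right).
\]
Hence there is $\tilde{f}\in\mathcal{F}$ such that $(\tilde{f},x,t)$ is also regular and\[
e^{-t-1}<|T_{f}x-T_{\tilde{f}}x|\le e^{-t}.
\]

Set $T:=T_{\tilde{f}}^{-1}T_{f}$, and write $\mathsf{k}_{x}^{-1}T\mathsf{k}_{x}$ as $z\mapsto(az+b)/(cz+d)$, with matrix tending to the identity. Then $|b|=(\frac{1}{2}+o(1))|T_{f}x-T_{\tilde{f}}x|$ and
\[
\phi_{x,t}^{-1}T\phi_{x,t}(z)=\frac{az+be^{t}}{ce^{-t}z+d}.
\]
Along a subsequence of $m$, these maps converge to $\mathsf{n}_{v}$ for some $0<|v|\le1/2$, and $U_{x,t}$ converges to some $V\in\mathcal{H}\setminus\mathcal{O}$. In particular, $T$ moves $p_{t}(x)$ by a bounded distance. Both triples are regular, $R_{m}\to\infty$, and
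\[
\frac{U\circ T}{U}=\frac{U\circ T_{f}}{U}\cdot\Big(\frac{U}{U\circ T_{\tilde{f}}}\circ T\Big).
\]
It follows that $V\circ\mathsf{n}_{v}$ is a constant multiple of $V$.

Finally, $d(o,\mathsf{n}_{kv}o)=O(\log|k|)$ as $k\to\pm\infty$, so Harnack's inequality forces the constant to be $1$. Thus $V\in\mathcal{P}\subset\mathcal{O}$. This contradiction proves the theorem.
\end{proof}

\section{\label{sec:main}Proof of the main result}

We return to the notation of the introduction. The following proposition collects standard consequences of the discretisation of Brownian motion.

\begin{prop}
\label{prop:disc}There are a probability measure $\theta_{0}$ with support $\Gamma$ and a number $\lambda_{0}>0$ such that the following holds for every admissible $\rho$. The measure $\theta:=\rho\theta_{0}$ satisfies the assumptions of Theorem \ref{thm:walk}. Its stationary measure is $\nu$, its Poisson boundary is $(B_{\rho},\pi\omega_{w_{0}})$, and
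\[
\lambda=2\chi\lambda_{0}\quad\text{and}\quad h=h_{\rho}\lambda_{0}.
\]
Moreover $h_{\rho}\le1$, with equality if and only if $\rho$ is injective.
\end{prop}

\begin{proof}
By the discretisation theorem of Furstenberg and Lyons--Sullivan \cite{Fu,LS} (see also \cite{BaL,DD1}), there is a probability measure $\theta_{0}$ with support $\Gamma$ such that $\omega_{w_{0}}$ is $\theta_{0}$-stationary and $\sum_{\gamma}\theta_{0}(\gamma)d(w_{0},\gamma w_{0})<\infty$. Let $(\upsilon_{n})$ be the associated random walk, and let $\lambda_{0}>0$ be its drift in $\HH^{2}$. A ball of radius $R$ about $w_{0}$ contains $O(e^{R})$ points of $\Gamma w_{0}$. Hence $H(\theta_{0})<\infty$, and the entropy $h_{0}$ of the walk is at most $\lambda_{0}$.

The sequence $\upsilon_{n}w_{0}$ converges to a point $\xi$ with law $\omega_{w_{0}}$. It stays within $o(n)$ of the point at distance $\lambda_{0}n$ on the ray towards $\xi$. The Poisson kernel at $\xi$ grows as $e^{t}$ along this ray, so the Furstenberg entropy of $\omega_{w_{0}}$ is $\lambda_{0}$. By the entropy criterion in Theorem \ref{thm:known}(2), we get $h_{0}=\lambda_{0}$, and $(\partial\HH^{2},\omega_{w_{0}})$ is the Poisson boundary of $\theta_{0}$.

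Since $\rho$ is parabolic at the punctures,
\begin{equation}
|\rho(\gamma)|=O_{\rho}\left(d(w_{0},\gamma w_{0})\right)\quad\text{for }\gamma\in\Gamma\label{eq:lip}
\end{equation}
(see \cite{DD1}). Thus $\theta$ satisfies the assumptions of Theorem \ref{thm:walk}. By the equivariance of $\Phi$, the measure $\nu$ is $\theta$-stationary. Bounded $\theta$-harmonic functions on $\rho(\Gamma)$ correspond to $\ker\rho$-invariant bounded $\theta_{0}$-harmonic functions on $\Gamma$, so the Poisson boundary of $\theta$ is $B_{\rho}$.

Brownian motion follows the ray towards $W_{\infty}$ at unit speed, with error $o(t)$, and $W_{\infty}$ also has law $\omega_{w_{0}}$. Couple the two processes so that $W_{\infty}=\xi$. Then $d(\upsilon_{n}w_{0},W_{\lambda_{0}n})=o(n)$, and hence $d(\upsilon_{n}w_{0},\gamma_{\lambda_{0}n}w_{0})=o(n)$. From (\ref{eq:lip}) and $|g|=2\log\Vert g\Vert$, we obtain $\lambda=2\chi\lambda_{0}$.

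The function $k(w):=\frac{d\pi\omega_{w}}{d\pi\omega_{w_{0}}}(\pi\xi)$ is an average of Poisson kernels of $\HH^{2}$, so $\log k$ is $1$-Lipschitz. Since $B_{\rho}$ is the Poisson boundary of $\theta$, we have $\frac{1}{n}\log k(\upsilon_{n}w_{0})\to h$. Therefore the limit defining $h_{\rho}$ exists and equals $h/\lambda_{0}$.

Finally, apply the entropy criterion to the quotient $B_{\rho}$ of the Poisson boundary of $\theta_{0}$. It gives $h\le h_{0}=\lambda_{0}$, with equality if and only if $\pi$ is an isomorphism. This happens exactly when $\ker\rho$ acts trivially on $\partial\HH^{2}$, that is, when $\rho$ is injective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\theta$ be as in Proposition \ref{prop:disc}. Its support is $\rho(\Gamma)$, so the two definitions of $\kappa$ agree. By Theorem \ref{thm:walk},
\[
\dim\nu=\min\left\{ \kappa,\frac{h}{\lambda}\right\} =\min\left\{ \kappa,\frac{h_{\rho}}{2\chi}\right\} .\qedhere
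\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{BaL} W.~Ballmann and F.~Ledrappier. Discretization of positive harmonic functions on Riemannian manifolds and Martin boundary. \emph{S\'emin. Congr.}, 1:77--92, 1996.

\bibitem{BHR} B.~B\'ar\'any, M.~Hochman, and A.~Rapaport. Hausdorff dimension of planar self-affine sets and measures. \emph{Invent. Math.}, 216:601--659, 2019.

\bibitem{BoL} P.~Bougerol and J.~Lacroix. \emph{Products of random matrices with applications to Schr\"odinger operators}. Birkh\"auser, 1985.

\bibitem{BG} J.~Bourgain and A.~Gamburd. On the spectral gap for finitely-generated subgroups of $\mathrm{SU}(2)$. \emph{Invent. Math.}, 171:83--121, 2008.

\bibitem{BV} E.~Breuillard and P.~P.~Varj\'u. On the dimension of Bernoulli convolutions. \emph{Ann. Probab.}, 47:2582--2617, 2019.

\bibitem{DD1} B.~Deroin and R.~Dujardin. Lyapunov exponents for surface group representations. \emph{Comm. Math. Phys.}, 340:433--469, 2015.

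\bibitem{DD2} B.~Deroin and R.~Dujardin. Complex projective structures: Lyapunov exponent, degree, and harmonic measure. \emph{Duke Math. J.}, 166:2643--2695, 2017.

\bibitem{DDK} B.~Deroin, C.~Dupont, and V.~Kleptsyn. The dimension of harmonic currents on foliated complex surfaces. arXiv:2503.09152, 2025.

\bibitem{De} Y.~Derriennic. Quelques applications du th\'eor\`eme ergodique sous-additif. \emph{Ast\'erisque}, 74:183--201, 1980.

\bibitem{Fu} H.~Furstenberg. Random walks and discrete subgroups of Lie groups. In \emph{Advances in probability and related topics, Vol.~1}, pages 1--63. Dekker, 1971.

\bibitem{GKM} D.~Gallo, M.~Kapovich, and A.~Marden. The monodromy groups of Schwarzian equations on closed Riemann surfaces. \emph{Ann. of Math. (2)}, 151:625--704, 2000.

\bibitem{Ho2} M.~Hochman. Dynamics on fractals and fractal distributions. arXiv:1008.3731, 2010.

\bibitem{Ho1} M.~Hochman. On self-similar sets with overlaps and inverse theorems for entropy. \emph{Ann. of Math. (2)}, 180:773--822, 2014.

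\bibitem{HS} M.~Hochman and B.~Solomyak. On the dimension of Furstenberg measure for $SL_{2}(\mathbb{R})$ random matrix products. \emph{Invent. Math.}, 210:815--875, 2017.

\bibitem{Ka1} V.~A.~Kaimanovich. Brownian motion and harmonic functions on covering manifolds. An entropy approach. \emph{Soviet Math. Dokl.}, 33:812--816, 1986.

\bibitem{Ka2} V.~A.~Kaimanovich. The Poisson formula for groups with hyperbolic properties. \emph{Ann. of Math. (2)}, 152:659--692, 2000.

\bibitem{KV} V.~A.~Kaimanovich and A.~M.~Vershik. Random walks on discrete groups: boundary and entropy. \emph{Ann. Probab.}, 11:457--490, 1983.

\bibitem{KK} S.~Kittle and C.~Kogler. The exact overlaps conjecture for self-similar measures on the real line. arXiv:2610.10511, 2026.

\bibitem{Le} F.~Ledrappier. Une relation entre entropie, dimension et exposant pour certaines marches al\'eatoires. \emph{C. R. Acad. Sci. Paris S\'er. I Math.}, 296:369--372, 1983.

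\bibitem{LL} F.~Ledrappier and P.~Lessa. Exact dimension of dynamical stationary measures. \emph{J. Mod. Dyn.}, 20, 2024.

\bibitem{LPZ} J.~Li, W.~Pan, and Z.~Zhang. Dimension of affine iterated function systems on $\mathbb{R}^{d}$. arXiv:2610.15485, 2026.

\bibitem{LS} T.~Lyons and D.~Sullivan. Function theory, random paths and covering spaces. \emph{J. Differential Geom.}, 19:299--323, 1984.

\bibitem{Ma} A.~Manning. The dimension of the maximal measure for a polynomial map. \emph{Ann. of Math. (2)}, 119:425--430, 1984.

\bibitem{OAI} OpenAI. The entropy-rate dimension formula for self-similar measures on the line. Preprint, 2026.

\bibitem{Ra} A.~Rapaport. Dimension of self-conformal measures associated to an exponentially separated analytic IFS on $\mathbb{R}$. Preprint, 2024.

\bibitem{RR} A.~Rapaport and H.~Ren. Dimension of Furstenberg measures on $\mathbb{CP}^{1}$. Preprint, 2025.

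\end{thebibliography}

\end{document}
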